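\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newtheorem{ex}{Example}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\Ker}{Ker}

\title[Vector bundles with bounded splitting types]
{Vector bundles on a projective space with bounded splitting types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an algebraically closed field of any characteristic, we classify the
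vector bundles on $\PP^n$ all of whose splitting types $(e_1,\dots,e_r)$
satisfy $\sum|e_i|\leq w$, provided that $n$ exceeds a polynomial in $w$.
The rank $r$ is arbitrary. These bundles are the cohomology bundles of
certain monads of line bundles. We also classify, in every characteristic,
the nef bundles with first Chern class $c$ when $n$ exceeds a cubic
polynomial in $c$; in this range, nefness on lines already implies global
generation.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Let $\E$ be a vector bundle of rank $r$ on $\PP^n$, defined over an
algebraically closed field $K$ of arbitrary characteristic. On a line $L$
we have $\E|_L\cong\bigoplus_{i=1}^r\OO_L(e_i(L))$, and we call
\[
w(\E)=\max_L\sum_{i=1}^r|e_i(L)|
\]
the \emph{weight} of $\E$. The argument behind the Babylonian tower theorem
of Barth--Van de Ven \cite{BV}, Tyurin \cite{Ty} and Sato \cite{Sa} shows
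that $\E$ splits into line bundles if $n$ is large compared with both
$w(\E)$ and $r$. It gives no information once the rank is allowed to grow
with $n$, and then splitting does fail: $T_{\PP^n}(-1)$ has weight one and
a null correlation bundle has weight two, however large $n$ is.

Unbounded rank is just what one meets in classifying nef bundles, whose
weight is their first Chern class $c_1$. That classification was begun, in
characteristic zero, by Peternell--Szurek--Wi\'sniewski \cite{PSW}. Its
usual tools, such as the vanishing theorems on $\PP(\E)$, are not available
in positive characteristic.

We are thus led to two problems: to find the form that the Babylonian tower
theorem takes without a bound on the rank, and to classify nef bundles with
given $c_1$ in all characteristics. We solve both when $n$ is large in terms
of the weight alone. Our main theorem is the following.

\begin{thm}\label{main}
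Let $w\geq 1$ and $n\geq(2w)^{14}$. A vector bundle $\E$ on $\PP^n$ has
weight at most $w$ if and only if it is the cohomology of a monad
\begin{equation}\label{monad}
0\to\bigoplus_j\OO(-b_j)\to\bigoplus_i\OO(a_i)\oplus\OO^{\oplus l}
\to\bigoplus_k\OO(d_k)\to 0
\end{equation}
where $a_i\neq 0$, $b_j>0$, $d_k>0$, $l\geq 0$, and
$\sum|a_i|+\sum b_j+\sum d_k\leq w$. The monad can be chosen so that this
sum equals $w(\E)$.
\end{thm}

All values of $a_i$, $b_j$ and $d_k$ occur. Indeed, for a globally generated
bundle $\V$, let $P(\V)$ be the dual of the kernel of
$H^0(\V)\otimes\OO\to\V$; then the direct sum of the bundles $\OO(a_i)$,
$P(\OO(b_j))$ and $P(\OO(d_k))^\vee$ is an example.

If no negative $e_i(L)$ occurs, a much smaller $n$ suffices.

\begin{thm}\label{nef}
Let $\E$ be a vector bundle on $\PP^n$ with $c_1=c\geq 1$ whose restriction
to every line is nef, and suppose that
\[
n\geq\tfrac12\,c(c-1)(3c-1)+3.
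\]
Then there is an exact sequence
\begin{equation}\label{resolution}
0\to\bigoplus_j\OO(-b_j)\to\bigoplus_i\OO(a_i)\oplus\OO^{\oplus l}\to\E\to 0
\end{equation}
with $a_i>0$, $b_j>0$ and $\sum a_i+\sum b_j=c$. In particular $\E$ is
globally generated.
\end{thm}

The earlier work closest to Theorem~\ref{main} is that of Coand\u{a}
\cite{Co}, which uses the method of \cite{CT}. He proves that a bundle
extends stably to every larger projective space if and only if it is the
cohomology of a monad of sums of line bundles. His bound on the dimension
depends on the intermediate cohomology of the given bundle. What has to be
added in order to obtain Theorem~\ref{main} is that the weight controls this
cohomology, and that it determines the total degree of the monad.

Theorem~\ref{nef} should be compared with a conjecture of
Anghel--Coand\u{a}--Manolache \cite[Conjecture 0.3]{ACM}, which predicts a
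resolution \eqref{resolution} for globally generated bundles in
characteristic zero as soon as $n\geq c+2$. Our hypotheses are weaker, since
the characteristic is arbitrary and only lines are tested. We do not,
however, reach the range $n\geq c+2$, and we do not claim that the bound on
$n$ in either theorem is optimal.

Both proofs rest on the inequality $|c_1^2-2c_2|\leq w^2$, which we prove
for bundles of weight at most $w$ and of any rank when $n\geq 8w^2$. It comes
from the direct image of $\E(-1)$ on the Grassmannian of lines, to which the
trivial summands of $\E|_L$ contribute nothing. By the next proposition, a
quadratic condition on $n$ is needed for this inequality, and therefore also
for Theorem~\ref{main}.

\begin{prop}\label{sharp}
For all $n\geq 2$ and $m\geq 1$ there exists a vector bundle on $\PP^n$ with
$c_1=0$, $c_2=m$ and weight at most $2\sqrt{2n-2}$.
\end{prop}

The plan of the paper is the following. In \S\ref{Preliminaries} we state
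the results of Horrocks and Coand\u{a} that we use. In \S\ref{SetUp} we
introduce the direct image on the Grassmannian and compute its Chern
polynomial. Four elementary lemmas are proved in \S\ref{Lemmas}, and the
inequality above (Lemma~\ref{key}) in \S\ref{KeyLemma}. We prove
Theorem~\ref{nef} in \S\ref{NefCase} and Theorem~\ref{main} in
\S\ref{ProofMain}. Some consequences and a question are given in
\S\ref{Remarks}. Lastly, \S\ref{Examples} contains the proof of
Proposition~\ref{sharp} and two examples concerning Theorem~\ref{nef}.

\subsection{Notation and conventions}
We always assume $n\geq 2$. Chern classes on a projective space are regarded
as integers, and for a vector bundle $\V$ we put
\[
s(\V)=c_1(\V)^2-2c_2(\V).
\]
Thus $s$ is additive in exact sequences and $s(\OO(a))=a^2$. We write
$H^i_*(\V)$ for the graded module $\bigoplus_kH^i(\V(k))$, and $L^d$ for a
linear subspace of dimension $d$. A bundle \emph{splits} if it is a direct
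sum of line bundles. A \emph{monad} is a three-term complex of vector bundles
whose first map is the inclusion of a subbundle and whose second map is
surjective. Note that $w(\E^\vee)=w(\E)$, and that the weight does not
increase under restriction to a linear subspace. We refer to \cite{Fu} for
Chow groups and Chern classes.

\section{Preliminaries}\label{Preliminaries}

The results in this section hold in every characteristic. By Horrocks'
criterion \cite{Ho}, a bundle $\V$ on $\PP^n$ splits if and only if
$H^i_*(\V)=0$ for $0<i<n$. If $H$ is a hyperplane and $1\leq i\leq n-2$, the
restriction sequence and Serre vanishing give
\begin{equation}\label{updown}
H^i_*(\V|_H)=0\iff H^i_*(\V)=H^{i+1}_*(\V)=0
\end{equation}
(see \cite[Lemma 2]{Co}). In particular, $\V$ splits if its restriction to
one plane splits.

We need the following case of \cite[Lemma 5]{Co}.

\begin{lemma}[Coand\u{a}]\label{lifting}
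Let $\V$ be a vector bundle on $\PP^n$, $n\geq 4$, let $L^3$ and $L^{n-4}$ be
disjoint linear subspaces, and let $\xi\in H^1(\V|_{L^3}(d))$. There exist at
most $\sum_{k<d}h^2(\V|_{L^3}(k))$ forms of positive degree on $L^{n-4}$ with
the following property: if $v$ is a common zero of these forms and $L^4$ is
the span of $L^3$ and $v$, then $\xi$ lifts to $H^1(\V|_{L^4}(d))$.
\end{lemma}

\section{Set-up for the proofs of Theorems~\ref{main} and \ref{nef}}
\label{SetUp}

Let $\E$ be a vector bundle on $\PP^n$. For a line $L$ we have
\[
h^0(\E|_L(-1))=\sum_{e_i(L)>0}e_i(L),\qquad
h^1(\E|_L(-1))=\sum_{e_i(L)<0}|e_i(L)|.
\]
The difference of these numbers is $c_1$, so they attain their maxima on the
same lines. Denote the maxima by $p$ and $q$, respectively. Then
\begin{equation}\label{pq}
p-q=c_1,\qquad p+q=w(\E),
\end{equation}
and $q=0$ if and only if $\E$ is nef on every line.

\subsection{The Grassmannian of lines}
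Let $G$ be the Grassmannian of lines in $\PP^n$, and $\cQ$ the rank two
bundle on $G$ with fibres $H^0(\OO_L(1))$. Denote the Chern roots of $\cQ$ by
$x$ and $y$. The Chow ring of $G$ is the quotient of $\mathbb{Z}[x+y,xy]$ by
two relations, of degrees $n$ and $n+1$. Hence \emph{there are no relations
in degree less than $n$}.

Let $f\colon\PP(\cQ)\to\PP^n$ and $\pi\colon\PP(\cQ)\to G$ be the projections
of the universal line. In the Grothendieck group of $\PP^n$ write
$[\E]=\sum_{a=0}^nm_a[\OO(a)]$ with $m_a\in\mathbb{Z}$. Then
\begin{equation}\label{moments}
c_1=\sum_a m_aa,\qquad s(\E)=\sum_a m_aa^2,
\end{equation}
and the class of $R\pi_*f^*\E(-1)$ is $\sum_{a\geq 1}m_a[S^{a-1}\cQ]$. Its
Chern polynomial is therefore the image in the Chow ring of the power series
\begin{equation}\label{C}
C(t;x,y)=\prod_{a=1}^n\prod_{j=0}^{a-1}
\bigl(1+(jx+(a-1-j)y)t\bigr)^{m_a}=\sum_{k\geq 0}C_k(x,y)t^k.
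\end{equation}
Here $C_k$ is a symmetric form of degree $k$. We put $C_k=0$ for $k<0$.

\subsection{The lines through a point}\label{pencil}
The lines through a point $o$ form a subvariety $\PP^{n-1}\subset G$, over
which the universal line is the blow-up $Z$ of $\PP^n$ at $o$. We keep the
letters $f\colon Z\to\PP^n$ and $\pi\colon Z\to\PP^{n-1}$ for the
projections. If $D$ is the exceptional divisor and $H$ the pullback of a
hyperplane, then
\begin{equation}\label{classes}
\pi^*\OO(1)=\OO_Z(H-D),\qquad \omega_\pi=\OO_Z(-H-D).
\end{equation}
Since $\cQ$ restricts to $\OO(1)\oplus\OO$ on $\PP^{n-1}$, formulas
\eqref{moments} and \eqref{C} give
\begin{equation}\label{c1F}
c_1\bigl(R\pi_*f^*\E(-1)\bigr)=\sum_a m_a\frac{a(a-1)}{2}
=\frac{s(\E)-c_1}{2}\qquad\text{on }\PP^{n-1}.
\end{equation}

\section{Lemmas}\label{Lemmas}

The first lemma goes back to Elencwajg--Forster \cite{EF}.

\begin{lemma}\label{plane}
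Let $\V$ be a vector bundle on $\PP^2$ with splitting type $(e_i)$ on some
line $L$. Then $2h^1(\V(k))\leq\sum e_i^2-s(\V)$ for all $k$.
\end{lemma}

\begin{proof}
Put $\V_0=\bigoplus\OO_{\PP^2}(e_i)$. The restriction sequences give
\[
h^0(\V(k))\leq\sum_{j\leq k}h^0(\V|_L(j))=h^0(\V_0(k)).
\]
The same inequality for $\V^\vee$ and Serre duality give
$h^2(\V(k))\leq h^2(\V_0(k))$. Hence
$h^1(\V(k))\leq\chi(\V_0(k))-\chi(\V(k))$. As $\V$ and $\V_0$ have the same
rank and first Chern class, the right hand side is $(s(\V_0)-s(\V))/2$ by the
Riemann--Roch formula.
\end{proof}

The next lemma is an effective form of the classical Babylonian tower
theorem. The idea of finding a cone of lines along which the bundle is
constant is taken from \cite{BV,Ty,Sa}.

\begin{lemma}\label{classical}
Let $\V$ be a vector bundle on $\PP^m$, $m\geq 2$. If every splitting type
$(e_i)$ of $\V$ satisfies $\sum_{i<j}|e_i-e_j|\leq m-2$, then $\V$ splits.
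\end{lemma}

\begin{proof}
Fix a point $o$. Among the splitting types on lines through $o$, choose one,
$(e_i)$, which is maximal for the dominance order. By semicontinuity the
lines through $o$ of this type form a closed subset $T\subset\PP^{m-1}$,
which we endow with the reduced structure.

Let $\rho$ be the rank of $\V$ and put $\V_0=\bigoplus\OO_{\PP^1}(e_i)$. The
stack of bundles of rank $\rho$ on $\PP^1$ is smooth of dimension $-\rho^2$.
The bundles isomorphic to $\V_0$ form a smooth locally closed substack of
dimension $-h^0(\V_0^\vee\otimes\V_0)$, hence of codimension
\[
h^1(\V_0^\vee\otimes\V_0)=\sum_{i<j}\max(|e_i-e_j|-1,0).
\]
The codimension of $T$ in $\PP^{m-1}$ is thus at most this number.

The Harder--Narasimhan filtration of $\V|_L$ induces a flag in the fibre of
$\V$ at $o$. This defines a morphism from $T$ to a flag variety whose
dimension is the number of pairs $i<j$ with $e_i\neq e_j$. Its non-empty
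fibres have dimension at least $m-1-\sum_{i<j}|e_i-e_j|\geq 1$. Let $\Gamma$
be the normalization of a complete irreducible curve in a fibre, let
$\varphi\colon S\to\Gamma$ be the family of lines, and let
$g\colon S\to\PP^m$ be the natural map.

As the splitting type is constant along $\Gamma$, the bundle $g^*\V$ has a
filtration with quotients $g^*\OO(e)\otimes\varphi^*\V_e$, where the $\V_e$
are bundles on $\Gamma$. Restricting to the section of $\varphi$ contracted
to $o$, we see that the $\V_e$ are the graded pieces of the flag at $o$. They
are trivial, because the flag is constant. Since $g(S)$ is a surface, it
follows that $s(\V)=\sum e_i^2$. By Lemma~\ref{plane}, $H^1_*(\V|_{L^2})=0$
for a plane $L^2$ containing a line of $T$. Therefore $\V|_{L^2}$ splits, and
so does $\V$.
\end{proof}

\begin{lemma}\label{blowup}
In the notation of \S\ref{pencil}, let $\V$ be a vector bundle on $\PP^n$,
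let $m\in\mathbb{Z}$ and $1\leq i\leq n-2$. Then restriction to
$Z\setminus D$ gives a surjection
\[
H^i(Z,f^*\V(mD))\to H^i(\PP^n\setminus\{o\},\V)=H^i(\PP^n,\V).
\]
\end{lemma}

\begin{proof}
The equality holds because $\V$ has depth $n$ at $o$. If $m\geq 0$, the
isomorphism $H^i(Z,f^*\V)\cong H^i(\PP^n,\V)$ factors through the map in
question. If $m<0$, then $Rf_*\OO_Z(mD)=\mathcal{I}_o^{-m}$, and
$H^i(\V\otimes\mathcal{I}_o^{-m})\to H^i(\V)$ is onto because
$\OO/\mathcal{I}_o^{-m}$ has finite support.
\end{proof}

\begin{lemma}\label{decrease}
Let $M$ be a finitely generated graded module over a polynomial ring in at
least two variables. Suppose that $M_k\neq 0$ and that every non-zero linear
form maps $M_{k-1}$ onto $M_k$. Then $\dim M_k<\dim M_{k-1}$.
\end{lemma}

\begin{proof}
Otherwise the determinant of the multiplication map would be a form of
positive degree on the space of linear forms having no non-trivial zero.
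\end{proof}

\section{Key Lemma}\label{KeyLemma}

Relations among Chern classes on the variety of lines are a classical tool
for uniform bundles \cite{EHS}. The following lemma requires neither
uniformity nor a bound on the rank. We show that the series \eqref{C} agrees
to high order with a rational function of small degree, and then compare two
of its specializations.

\begin{lemma}\label{key}
Let $\E$ be a vector bundle on $\PP^n$ of weight at most $w$, where
$w\geq 1$. Suppose that $n\geq 8w^2$, or that $q=0$ and $n\geq 3w$. Then
\[
|s(\E)|\leq w^2.
\]
\end{lemma}

\begin{proof}
Put $N=3w-1+q$. In both cases
\begin{equation}\label{degreebound}
(q+1)N+pq<n;
\end{equation}
in the first case this follows from $(w+1)(4w-1)+w^2/4<8w^2$.

\emph{Step 1.} We claim that all minors of size $q+1$ of the matrix
\begin{equation}\label{matrix}
\bigl(C_{k-j}(x,y)\bigr)_{p<k\leq N,\ 0\leq j\leq q}
\end{equation}
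are zero as polynomials in $x$ and $y$.

The lines with $h^1(\E|_L(-1))=q$ form a non-empty closed subset of $G$. Let
$\Sigma$ be an irreducible component of it, with the reduced structure. Near
a point of $\Sigma$, the complex $R\pi_*f^*\E(-1)$ is represented by a
$q\times p$ matrix of functions, and the closed subset is the zero set of
this matrix. Hence $\Sigma$ has codimension at most $pq$.

Over $\Sigma$, the spaces $H^0(\E|_L(-1))$ and $H^1(\E|_L(-1))$ are the
fibres of vector bundles $\F^0$ and $\F^1$ of ranks $p$ and $q$, and the
class of $R\pi_*f^*\E(-1)$ restricts to $[\F^0]-[\F^1]$. As operators on the
Chow groups of $\Sigma$ we therefore have
\[
\sum_{j=0}^qC_{k-j}(x,y)\,c_j(\F^1)=c_k(\F^0)=0\qquad\text{for }k>p.
\]
Since $c_0(\F^1)=1$, Cramer's rule shows that any minor $\Delta$ of size
$q+1$ of \eqref{matrix} acts as zero. Thus $\Delta\cdot[\Sigma]=0$ in the
Chow ring of $G$. The form $\Delta$ has degree at most $(q+1)N$, so this
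product has degree less than $n$ by \eqref{degreebound}. There are no
relations in these degrees, and $[\Sigma]\neq 0$. Hence $\Delta=0$.

\emph{Step 2.} Give $x$ and $y$ any complex values. By Step 1 the columns of
\eqref{matrix} are linearly dependent. So there are polynomials
$U,V\in\mathbb{C}[t]$ with $V\neq 0$, $\deg U\leq p$, $\deg V\leq q$ and
\[
V(t)\,C(t;x,y)\equiv U(t)\pmod{t^{N+1}}.
\]
As $C(0;x,y)=1$, the polynomials $U$ and $V$ have the same lowest term, and
its degree is at most $q$. Dividing by this term, we get
\begin{equation}\label{pade}
C(t;x,y)\equiv\frac{\prod_{i=1}^p(1+\gamma_it)}{\prod_{i=1}^q(1+\gamma_i't)}
\pmod{t^{3w}}
\end{equation}
for some complex numbers $\gamma_i$ and $\gamma_i'$, which may be zero.

\emph{Step 3.} For a polynomial $u\in\mathbb{C}[z]$ of degree less than $3w$
put
\[
\lambda(u)=\sum_a m_a\,a\,u(a).
\]
We compute $\lambda$ in two ways.

First take $(x,y)=(1,1)$, so that $C=\prod_a(1+(a-1)t)^{am_a}$. Taking
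logarithms in \eqref{pade} gives
\[
\sum_a m_a\,a\,(a-1)^k=\sum_{i=1}^p\gamma_i^k-\sum_{i=1}^q\gamma_i'^{\,k}
\]
for $1\leq k<3w$. With the convention $0^0=1$ this holds for $k=0$ as well,
by \eqref{pq} and \eqref{moments}. Hence
$\lambda(u)=\sum u(\gamma_i+1)-\sum u(\gamma_i'+1)$. Collecting equal
arguments, we obtain
\begin{equation}\label{first}
\lambda(u)=\sum_{\zeta\in\mathbb{C}}\mu_\zeta\,u(\zeta),\qquad
\mu_\zeta\in\mathbb{Z},\qquad\sum_\zeta|\mu_\zeta|\leq w.
\end{equation}

Next take $(x,y)=(1,0)$, and call the numbers in \eqref{pade} $\delta_i$ and
$\delta_i'$. In the same way,
\[
\sum_a m_a\sum_{j=0}^{a-1}v(j)=\sum_{i=1}^pv(\delta_i)-\sum_{i=1}^qv(\delta_i')
\]
for every polynomial $v$ of degree less than $3w$. We apply this to
$v(z)=(z+1)u(z+1)-zu(z)$, which has the same degree as $u$. The left hand
side telescopes to $\lambda(u)$. Therefore
\begin{equation}\label{second}
\lambda(u)=\sum_{\zeta\in\mathbb{C}}\nu_\zeta\,\zeta\,u(\zeta),\qquad
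\nu_\zeta\in\mathbb{Z},
\end{equation}
where at most $2w$ of the $\nu_\zeta$ are non-zero.

Altogether at most $3w$ points $\zeta$ occur in \eqref{first} and
\eqref{second}, and $u$ can take arbitrary values at these points. Hence
$\mu_\zeta=\nu_\zeta\zeta$ for all $\zeta$. If $\mu_\zeta\neq 0$, then
$\nu_\zeta$ is a non-zero integer, and so $|\zeta|\leq|\mu_\zeta|$. Now
\eqref{moments} and \eqref{first} with $u(z)=z$ give
\[
|s(\E)|=\Bigl|\sum_\zeta\mu_\zeta\zeta\Bigr|\leq\sum_\zeta\mu_\zeta^2\leq w^2.
\qedhere
\]
\end{proof}

The bundles $\OO(w)$ and $P(\OO(w))$ have $s=w^2$ and $s=-w^2$, so the
inequality cannot be improved.

\section{Proof of Theorem~\ref{nef}}\label{NefCase}

Here $q=0$ and $w(\E)=c$. The hypothesis on $n$ implies $n\geq 3c$ and
$n\geq c^2$. Fix any point $o$, use the notation of \S\ref{pencil}, and put
\[
\F=\pi_*f^*\E(-1).
\]
Since $H^1(\E|_L(-1))=0$ for all $L$, we have $R^1\pi_*f^*\E(-1)=0$, and $\F$
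is a vector bundle of rank $c$ on $\PP^{n-1}$ with fibres $H^0(\E|_L(-1))$.

\subsection{The bundle $\F$ splits}
Restriction to the divisor $cD$ gives a morphism
\[
\F\to\pi_*\bigl(f^*\E(-1)\otimes\OO_{cD}\bigr).
\]
It is injective on each fibre, because the summands of $\E|_L(-1)$ have
degree at most $c-1$, so that no non-zero section vanishes to order $c$ at
$o$. The target has a filtration with quotients $\OO(j)^{\oplus r}$ for
$0\leq j\leq c-1$, and it is their direct sum since $n-1\geq 2$. Dualizing,
we see that $\F^\vee(c-1)$ is globally generated.

By \eqref{c1F} and Lemma~\ref{key},
\[
c_1(\F^\vee(c-1))=c(c-1)+\frac{c-s(\E)}{2}\leq\frac{c(3c-1)}{2}.
\]
A splitting type $(e_1,\dots,e_c)$ of $\F^\vee(c-1)$ has non-negative
entries, and hence
\[
\sum_{i<j}|e_i-e_j|\leq(c-1)\sum_ie_i\leq\frac{c(c-1)(3c-1)}{2}\leq n-3.
\]
Lemma~\ref{classical} with $m=n-1$ now shows that
\begin{equation}\label{Fsplits}
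\F\cong\OO(\beta_1)\oplus\dots\oplus\OO(\beta_c),\qquad\beta_i\leq c-1.
\end{equation}

\subsection{The cohomology of $\E$}
By \eqref{classes} and the projection formula,
\[
H^i(\F(k+1))=H^i\bigl(Z,f^*\E(k)\otimes\OO_Z(-(k+1)D)\bigr).
\]
Thus \eqref{Fsplits} and Lemma~\ref{blowup} give
\begin{equation}\label{nefvanishing}
H^i_*(\E)=0\qquad\text{for }1\leq i\leq n-2.
\end{equation}
For $i=1$ and $k=0$ we also get $H^1(\E\otimes\mathcal{I}_o)=H^1(\F(1))=0$.
As $o$ was arbitrary, $\E$ is globally generated.

By \eqref{classes} and duality for $\pi$, we have
$R\pi_*\bigl(f^*\E^\vee\otimes\OO_Z(-D)\bigr)\cong\F^\vee[-1]$. Therefore
\[
H^0(\F^\vee(k))=H^1\bigl(Z,f^*\E^\vee(k)\otimes\OO_Z(-(k+1)D)\bigr).
\]
Lemma~\ref{blowup} then yields a graded surjection
$H^0_*(\F^\vee)\to H^1_*(\E^\vee)$. It commutes with multiplication by the
linear forms vanishing at $o$. In view of \eqref{Fsplits}, the module
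$H^1_*(\E^\vee)$ is generated by at most $c$ elements, of degrees at most
$c-1$.

\subsection{The resolution}
By \eqref{nefvanishing}, the module $H^0_*(\E)$ has projective dimension at
most one. Its minimal free resolution gives an exact sequence
\[
0\to\cB\to\cA\to\E\to 0,
\]
where $\cA$ and $\cB$ split and every non-zero entry of the map $\cB\to\cA$
has positive degree. The module $H^1_*(\E^\vee)$ is the cokernel of
$H^0_*(\cA^\vee)\to H^0_*(\cB^\vee)$, so the summands $\OO(\beta)$ of $\cB$
correspond to its minimal generators of degree $\beta$. Hence $\cB$ has at
most $c$ summands, each of degree at most $c-1$.

Since $\E$ is globally generated, the summands of $\cA$ of non-negative
degree already map onto $\E$. Consequently $\cB$ maps onto any summand of
$\cA$ of negative degree. Such a surjection would be given by at most
$c\leq n$ forms of positive degree without a common zero, which is
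impossible. Thus $\cA$ has no summand of negative degree.

The number of summands of $\cA$ of positive degree is now at most
\[
c_1(\cA)=c+c_1(\cB)\leq c+c(c-1)=c^2\leq n.
\]
A summand of $\cB$ of non-negative degree could map only to these summands,
by forms of positive degree, and so would not be a subbundle of $\cA$.
Therefore all summands of $\cB$ have negative degree. This is the sequence
\eqref{resolution}, and comparing first Chern classes gives
$\sum a_i+\sum b_j=c$. \qed

\section{Proof of Theorem~\ref{main}}\label{ProofMain}

Suppose first that $\E$ is the cohomology of a monad \eqref{monad}. Restrict
the monad to a line $L$ and twist it by $\OO_L(-1)$. Then
$h^0(\E|_L(-1))+h^1(\E|_L(-1))$ is at most the total dimension of the
cohomology of the three terms. Hence
\begin{equation}\label{upper}
w(\E)\leq\sum|a_i|+\sum b_j+\sum d_k.
\end{equation}

From now on assume that $w(\E)\leq w$ and $n\geq(2w)^{14}$. We shall
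construct a monad \eqref{monad} for which equality holds in \eqref{upper}.
By Lemma~\ref{key} we have $|s(\E)|\leq w^2$. Everything that we prove for
$\E$ applies also to $\E^\vee$.

\subsection{The cohomology on $L^2$ and $L^3$}\label{bounds}
Let $L^2$ be any plane. Lemma~\ref{plane} gives $h^1(\E|_{L^2}(k))\leq w^2$
for all $k$. If $k\geq w-1$, then $H^1(\E|_L(k))=0$ for every line $L$, so
every non-zero linear form maps $H^1(\E|_{L^2}(k-1))$ onto
$H^1(\E|_{L^2}(k))$. By Lemma~\ref{decrease}, $H^1(\E|_{L^2}(k))=0$ for
$k\geq w^2+w-2$. Applying this to $\E^\vee$ and using Serre duality, we
obtain
\begin{equation}\label{planebound}
H^1(\E|_{L^2}(k))=0\ \text{ unless }-2w^2\leq k<2w^2,\qquad
\dim H^1_*(\E|_{L^2})\leq 4w^4.
\end{equation}

Next fix $L^3$ and put $M=H^1_*(\E|_{L^3})$. If a non-zero linear form $h$
defines the plane $L^2\subset L^3$, then $M/hM$ embeds in
$H^1_*(\E|_{L^2})$. From \eqref{planebound} we deduce:
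\begin{enumerate}
\item $M$ is generated by at most $4w^4$ elements, whose degrees have
absolute value at most $2w^2$;
\item $M_k=0$ for $k<-2w^2$, and $\dim M_k\leq 4w^4$ for all $k$;
\item if $k\geq 2w^2$, every non-zero linear form maps $M_{k-1}$ onto $M_k$.
\end{enumerate}
By (2), (3) and Lemma~\ref{decrease}, $M_k=0$ for $k\geq 2w^2+4w^4$. Hence
$\dim M\leq 4w^4(4w^2+4w^4)\leq 32w^8$. The same bound for $\E^\vee$ and
Serre duality give
\begin{equation}\label{H2bound}
\dim H^2_*(\E|_{L^3})\leq 32w^8.
\end{equation}

\subsection{Vanishing of the middle cohomology}
This step follows \cite{Co}. Choose $L^{n-4}$ disjoint from $L^3$, and apply
Lemma~\ref{lifting} to each of the generators in (1). By \eqref{H2bound} we
obtain at most $128w^{12}\leq n-4$ forms on $L^{n-4}$, and these have a
common zero. Thus there is an $L^4\supset L^3$ such that
$H^1_*(\E|_{L^4})\to M$ is surjective. The maps
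$H^2(\E|_{L^4}(k-1))\to H^2(\E|_{L^4}(k))$ given by the equation of $L^3$ are
then injective for all $k$, so $H^2_*(\E|_{L^4})=0$ by Serre vanishing.
Repeated use of \eqref{updown} gives
\begin{equation}\label{middle}
H^i_*(\E)=0\qquad\text{for }2\leq i\leq n-2.
\end{equation}

By \eqref{middle} and \eqref{updown}, $H^2_*(\E|_{L^d})=0$ for every $L^d$
with $d\geq 4$. Hence $M$ is the quotient of $H^1_*(\E)$ by the linear
equations of $L^3$. By Nakayama's lemma, assertion (1) of \S\ref{bounds}
holds for $H^1_*(\E)$. It holds likewise for $H^1_*(\E^\vee)$.

\subsection{The monad}
We use Horrocks' method of killing cohomology (see \cite{BH}). Minimal
generators of $H^1_*(\E)$ define an extension
\[
0\to\E\to\E'\to\cD\to 0,\qquad\cD=\bigoplus_k\OO(d_k),
\]
with $H^1_*(\E')=0$ and $H^i_*(\E')\cong H^i_*(\E)$ for $2\leq i\leq n-1$.
Minimal generators of $H^1_*(\E'^\vee)\cong H^1_*(\E^\vee)$ define in turn an
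extension
\[
0\to\cB\to\cA\to\E'\to 0,\qquad\cB=\bigoplus_j\OO(-b_j),
\]
with $H^1_*(\cA^\vee)=0$. By \eqref{middle}, $\cA$ has no intermediate
cohomology. Hence $\cA=\cA_0\oplus\OO^{\oplus l}$, where
$\cA_0=\bigoplus_i\OO(a_i)$ and $a_i\neq 0$. The bundle $\E$ is the
cohomology of the monad $\cB\to\cA\to\cD$. After cancelling summands that are
mapped isomorphically to one another, we may assume that all non-zero entries
of the two maps have positive degree.

By (1), each of $\cB$ and $\cD$ has at most $4w^4$ summands, and
$|b_j|,|d_k|\leq 2w^2$. Since $s$ is additive, we get
\begin{equation}\label{apriori}
\begin{gathered}
\sum|b_j|\leq 8w^6,\qquad\sum|d_k|\leq 8w^6,\\
\sum|a_i|\leq\sum a_i^2=s(\E)+\sum b_j^2+\sum d_k^2\leq 33w^8.
\end{gathered}
\end{equation}
In particular $\cA_0$ has rank at most $n$. If some $b_j$ were non-positive,
then $\OO(-b_j)$ would map only to $\cA_0$, by at most $n$ forms of positive
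degree, and would not be a subbundle. Hence all $b_j$ are positive. Dually,
all $d_k$ are positive. So our monad has the form \eqref{monad}.

\subsection{A line of maximal weight}
Put $a=\sum|a_i|$, $b=\sum b_j$ and $d=\sum d_k$. It remains to find a line
$L$ with $\sum|e_i(L)|=a+b+d$.

Let $\Phi$ be the collection of non-zero entries of the maps $\cB\to\cA_0$
and $\cA_0\to\cD$. It has at most $a(b+d)$ members. As
$|a_i|+b_j\leq 2|a_i|b_j$ and $|a_i|+d_k\leq 2|a_i|d_k$, the sum of their
degrees is at most $2a(b+d)$. By \eqref{apriori} we have $a(b+d)\leq n$, so
the members of $\Phi$ have a common zero $o\in K^{n+1}\setminus\{0\}$.

Let $v$ vary in a complement of $Ko$ in $K^{n+1}$. Denote by
$\alpha\colon\cB\to\OO^{\oplus l}$ and $\beta\colon\OO^{\oplus l}\to\cD$ the
remaining components of the monad, and expand
\[
\phi(o+tv)=\sum_{\kappa\geq 1}t^\kappa\phi_\kappa(v)\quad(\phi\in\Phi),
\]
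\[
\alpha(o+tv)=\sum_{\kappa\geq 0}t^\kappa\alpha_\kappa(v),\qquad
\beta(o+tv)=\sum_{\iota\geq 0}t^\iota\beta_\iota(v).
\]
Consider the equations
\begin{equation}\label{system}
\phi_\kappa(v)=0\quad(\phi\in\Phi,\ \kappa\geq 1),\qquad
\beta_\iota(v)\,\alpha_\kappa(v)=0\quad(\iota+\kappa\geq 1).
\end{equation}
They are homogeneous of positive degree in $v$. The first group consists of
at most $2a(b+d)$ equations. In the second group, the pair of summands
$\OO(-b_j)$, $\OO(d_k)$ contributes at most $(b_j+1)(d_k+1)-1\leq 3b_jd_k$
scalar equations. By \eqref{apriori} the total number is at most
\[
2a(b+d)+3bd\leq 1056w^{14}+192w^{12}\leq n-1.
\]
Hence \eqref{system} has a solution $v\neq 0$. Let $L$ be the line spanned by
$o$ and $v$.

The maps $\cB\to\cA_0$ and $\cA_0\to\cD$ vanish on $L$. Since the composite
of the two maps of the monad is zero, we also have
$\beta_0\alpha_0=\beta(o)\alpha(o)=0$. Let $W\subset K^l$ be the span of the
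columns of all the $\alpha_\kappa(v)$, and let $W'$ be a complement of $W$.
Then $\alpha|_L$ takes its values in $W\otimes\OO_L$, and $\beta|_L$ vanishes
on $W\otimes\OO_L$. Therefore
\[
\E|_L\cong\cA_0|_L\ \oplus\ (W\otimes\OO_L)/\cB|_L\ \oplus\
\Ker(W'\otimes\OO_L\to\cD|_L).
\]
The second summand is globally generated of degree $b$, and the dual of the
third is globally generated of degree $d$. Thus $\sum|e_i(L)|=a+b+d$.
Together with \eqref{upper}, this shows that $a+b+d=w(\E)\leq w$. \qed

\section{Several remarks on Theorems~\ref{main} and \ref{nef}}\label{Remarks}

\begin{rmk}
Mohan Kumar--Peterson--Rao \cite{KPR} proved that a bundle of rank less than
$n-1$ on $\PP^n$, $n\geq 4$, splits if it satisfies \eqref{middle}. Hence,
for $n\geq(2w)^{14}$, \emph{every bundle of weight at most $w$ and rank at
most $n-2$ splits}. For odd $n$ and $w\geq 2$, null correlation bundles show
that this bound on the rank is the best possible.
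\end{rmk}

\begin{rmk}
Let $\E$ be as in Theorem~\ref{nef}, and write \eqref{resolution} as
$0\to\cB\to\cA\to\E\to 0$. In any characteristic, $S^m\E$ is resolved by the
bundles $\bigwedge^j\cB\otimes S^{m-j}\cA$, which are sums of line bundles of
degree at least $-c$. Therefore
\[
H^i(S^m\E(k))=0\qquad\text{for }i>0,\ m\geq 0,\ k\geq c-n.
\]
This is the statement of the Griffiths vanishing theorem for $\E$, which thus
holds in positive characteristic in this range. Moreover $\E$ lifts to
characteristic zero, since one can lift the matrix $\cB\to\cA$ to the ring of
Witt vectors.
\end{rmk}

\begin{rmk}
Suppose in addition that $H^0(\E^\vee)=H^1(\E^\vee)=0$. Dualizing
\eqref{resolution}, we find that $\OO^{\oplus l}\to\bigoplus\OO(b_j)$ is the
evaluation map. Every morphism $\OO(-a_i)\to\bigoplus\OO(b_j)$ factors
through it. Hence $\E\cong\bigoplus\OO(a_i)\oplus P(\bigoplus\OO(b_j))$,
which is the form used in \cite[Conjecture 0.3]{ACM}.
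\end{rmk}

The lower bounds of the next section leave room for the following
possibilities.

\begin{question}
Is there a constant $\kappa$ such that Theorem~\ref{main} holds for
$n\geq\kappa w^2$, and Theorem~\ref{nef} for $n\geq\kappa c$?
\end{question}

\section{Some examples}\label{Examples}

\begin{proof}[Proof of Proposition~\ref{sharp}]
The space of morphisms $T_{\PP^n}(-1)\to\OO(1)$ is
$H^0(\Omega_{\PP^n}(2))=\bigwedge^2H^0(\OO(1))$. This is also the space of
Pl\"ucker linear forms on $G$, and the value of such a form at a line $L$ is
its restriction to $H^0(\Omega_L(2))$.

Let $\omega$ be an $m\times m$ matrix with entries in this space. Let $\E$ be
the kernel of the surjection
\[
T_{\PP^n}(-1)^{\oplus m}\oplus\bigl(H^0(\OO(1))\otimes\OO\bigr)^{\oplus m}
\to\OO(1)^{\oplus m}
\]
given by $\omega$ and by evaluation. Its Chern polynomial is $(1-t^2)^{-m}$,
so $c_1=0$ and $c_2=m$. Since
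$T_{\PP^n}(-2)|_L\cong T_L(-2)\oplus\OO_L(-1)^{\oplus n-1}$, the spaces
$H^0(\E|_L(-1))$ and $H^1(\E|_L(-1))$ are the kernel and the cokernel of the
matrix $\omega(L)$.

For a fixed line $L$, the matrices $\omega$ for which $\omega(L)$ has corank
at least $k$ form a subset of codimension $k^2$. As $\dim G=2n-2$, a general
$\omega$ has corank at most $\sqrt{2n-2}$ at every line. For such an $\omega$
we have $w(\E)\leq 2\sqrt{2n-2}$.
\end{proof}

The cohomology of a monad as in Theorem~\ref{main} satisfies
$|s(\E)|\leq w^2$. So the conclusion of that theorem is false whenever
$2\leq n\leq w^2/8+1$.

\begin{ex}
For $n\geq 3$, the bundle $\Omega_{\PP^n}(2)$ is globally generated with
$c_1=n-1$. It has no resolution \eqref{resolution}, because
$H^1(\Omega_{\PP^n})\neq 0$. Hence, for $c\geq 2$, the bound in
Theorem~\ref{nef} cannot be lowered below $c+2$.
\end{ex}

\begin{ex}
Without a condition on $n$, nefness on lines does not imply nefness. Let
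$Y\subset\PP^2$ be a finite set of at least five points, no three of them
collinear. Serre's construction (see \cite[Chap.~I, \S5]{OSS}) gives a vector
bundle $\E$ with $c_1=2$ in an exact sequence
\[
0\to\OO\to\E\to\mathcal{I}_Y(2)\to 0.
\]
On a line meeting $Y$ in $j\leq 2$ points, $\E$ is an extension of $\OO(2-j)$
by $\OO(j)$, and so it is nef. On the smooth conic through five points of
$Y$, it has a quotient line bundle of negative degree.
\end{ex}

\end{document}
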